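\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\del}{\partial}
\newcommand{\lin}[1]{\langle #1\rangle}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CB}{\mathrm{CB}}
\newcommand{\tH}{\mathrm{H}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\vol}{\mathrm{vol}}
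\newcommand{\BB}{\mathrm{Bar}}

\title{Syzygies of the Steinberg Module Come from Bounded Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lee--Szczarba showed that the Steinberg module of $\GL_n$ is resolved by sharblies, that is, by finite spanning sets of vectors. Let $\cO$ be $\Z$ or a Euclidean imaginary quadratic number ring. We prove that over $\cO$, in each fixed degree, it suffices to use sharblies whose determinants are bounded independently of $n$. We deduce that each Tor group of the Steinberg monoid of $\cO$ vanishes in all large ranks, and that the reduced homology of the common basis complex $\CB_n(\cO)$ vanishes in degrees up to $n+d$ once $n$ is large compared to $d$. This is a qualitative form of Rognes' connectivity conjecture, and it holds even for the three imaginary quadratic rings where the conjecture is known to be false. As an application, the integral Steinberg homology of congruence subgroups of type $\Gamma_1$ vanishes in each fixed degree for large $n$.
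\end{abstract}

\tableofcontents

\section{Introduction}

Steinberg modules govern both the high degree cohomology of arithmetic groups and the rank filtration of algebraic K-theory. In both settings one wants a resolution of the Steinberg module of $\GL_n$ whose complexity, in a given degree, does not grow with $n$. Over number rings, partial resolutions of this kind have been built one degree at a time, and with rapidly increasing difficulty. In this paper we give an argument that works in all degrees.

Throughout, $\cO$ is either $\Z$ or the ring of integers of $\Q(\sqrt{-m})$ with $m\in\{1,2,3,7,11\}$, and $K$ is its field of fractions. A \emph{lattice} is a free $\cO$-module of finite rank.

\paragraph{Borel--Serre duality.}
For a lattice $L$ of rank $n$, the \emph{Steinberg module} $\St(L)$ is the reduced homology of the Tits building of $L\otimes K$ in degree $n-2$. We write $\St_n=\St(\cO^n)$. By Borel--Serre \cite{BS}, every finite-index subgroup $\Gamma\subset\SL_n(\cO)$ satisfies
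\[
\tH^{\nu-d}(\Gamma;\Q)\cong \tH_d(\Gamma;\St_n\otimes\Q),
\]
where $\nu=\binom n2$ for $\cO=\Z$ and $\nu=n^2-n$ otherwise. So the first terms of a resolution of $\St_n$ control the cohomology of $\Gamma$ in low codimension.

\paragraph{The Sharbly resolution.}
Lee--Szczarba \cite[Theorem 3.1]{LS} constructed a resolution
\[
\dots\to\Sh_1(L)\to\Sh_0(L)\to\St(L)\to0,
\]
in which $\Sh_d(L)$ is generated by the sets of $n+d$ nonzero vectors of $L$ that span $L\otimes K$. These sets are called \emph{sharblies} of degree $d$. Pal \cite{Pal} recently built a resolution of the symplectic Steinberg module out of these complexes. As she points out, such resolutions are very large, and small ones are hard to find.

A natural measure of the size of a sharbly $U$ is its \emph{volume}
\[
\vol(U)=\sum_{b\subset U,\ |b|=n}|\det b|^2,
\]
where determinants are taken with respect to an $\cO$-basis of $L$. A chain has \emph{volume at most $D$} if each of its terms does. Ash--Rudolph \cite{AR} proved that sharblies of volume $1$ generate $\St(L)$. Over $\Z$, a small presentation was found by Bykovski\u{\i} \cite{Byk} and reproved by Church--Putman \cite{CP}. Br\"uck--Miller--Patzt--Sroka--Wilson \cite{BMPSW} extended it by one more term, with the help of a computer. Kupers--Miller--Patzt--Wilson \cite{KMPW} obtained presentations over the Gaussian and Eisenstein integers. Our first result bounds volumes in every degree.

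\begin{theorem}\label{thm:volume}
For every $d\geq0$ and $D\geq1$ there is a number $D'$ with the following property. Let $L$ be a lattice of any rank, and let $z\in\Sh_d(L)$ be a chain such that $\del z$ has volume at most $D$. Then $z$ differs by a boundary from a chain of volume at most $D'$.
\end{theorem}

For one fixed rank, this follows from the finiteness of the Voronoi complex. The content of the theorem is that $D'$ does not depend on the rank.

\paragraph{Rognes' connectivity conjecture.}
Concatenation of sharblies gives products $\St(L_1)\otimes\St(L_2)\to\St(L_1\oplus L_2)$. The resulting structure is the \emph{Steinberg monoid} of Miller--Nagpal--Patzt \cite{MNP}. Let $\Tor_p(L)$ be the $p$-th homology group of its bar complex, whose degree $p$ term is
\[
\bigoplus_{L=L_1\oplus\dots\oplus L_p,\ L_i\neq0}\St(L_1)\otimes\dots\otimes\St(L_p).
\]
Thus $\Tor_1(L)$ and $\Tor_2(L)$ record the generators and relations of $\St(L)$ that do not come from smaller rank, and the other groups record the new higher syzygies. Our main result is the following.

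\begin{theorem}\label{thm:tor}
For every $p$ there is an integer $n_0(p)$ such that $\Tor_j(\cO^n)=0$ for all $j\leq p$ and all $n\geq n_0(p)$.
\end{theorem}

The \emph{common basis complex} $\CB_n(\cO)$ has the proper nonzero summands of $\cO^n$ as vertices. A set of summands forms a simplex if some basis of $\cO^n$ contains a basis of each of them. Rognes \cite{Rog} showed that these complexes describe the quotients of the rank filtration of the K-theory spectrum. He conjectured that they are $(2n-4)$-connected over Euclidean domains and local rings. Miller--Patzt--Wilson \cite{MPW} proved this for fields, and related the conjecture to the statement that one can take $n_0(p)=p+1$. Over $\Z$ the conjecture is known in low ranks and open in general; see \cite[Section 1]{BMP}. Br\"uck--Miller--Piterman \cite{BMP} have just disproved it for the integers of $\Q(\sqrt{-m})$ with $m=2,7,11$, among other rings, and they ask for a replacement that could account for stability phenomena in high degree cohomology. Theorem \ref{thm:tor} provides one for our six rings.

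\begin{corollary}\label{cor:CB}
For every $d$, we have $\widetilde\tH_j(\CB_n(\cO);\Z)=0$ for all $j\leq n+d$ and all $n\geq n_0(d+3)$.
\end{corollary}

The function $n_0$ produced by our proof grows extremely fast. In particular, we do not prove Rognes' conjecture for $\Z$, or any linear range in Theorem \ref{thm:tor}.

\paragraph{Congruence subgroups.}
For a finite $\cO$-module $G$ and a homomorphism $\theta:\cO^n\to G$, let $\Gamma_\theta$ be the group of all $\gamma\in\SL_n(\cO)$ with $\theta\gamma=\theta$. When $G=\cO/J$ and $\theta$ is a coordinate function, this is the congruence subgroup $\Gamma_1(J)$, which has finite index in the Hecke congruence subgroup $\Gamma_0(J)$.

\begin{theorem}\label{thm:cong}
For every $d$ and $G$ there is an integer $n_1$ such that
\[
\tH_d(\Gamma_\theta;\St_n)=0
\]
for all $n\geq n_1$ and all $\theta:\cO^n\to G$. Consequently $\tH^{\nu-d}(\Gamma;\Q)=0$ for every group $\Gamma$ with $\Gamma_\theta\subset\Gamma\subset\SL_n(\cO)$.
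\end{theorem}

For Hecke congruence subgroups of prime level in $\SL_n(\Z)$, Abdelnaim--Miller \cite{AM} prove rational vanishing results in codimensions $1$ and $2$. For $\SL_n(\Z)$ itself, the sharp rational range is the conjecture of Church--Farb--Putman \cite{CFP}, for which Deng \cite{Deng} has announced a proof using automorphic forms.

\paragraph{Proof outline.}
The Ash--Rudolph algorithm lowers the determinant of a basis by exchanging one of its vectors for a lattice vector $w$ whose coordinates are all less than $1$ in absolute value. In higher degree several such vectors must be inserted at once, and their minors can be large. This is why the algorithm does not generalize directly.

We avoid the problem by arranging that different vectors $w$ use essentially disjoint sets of coordinates. The tool is the move that replaces a vector $u'$ by $u+u'$, which subtracts one coordinate from another. By the pigeonhole principle, these moves can make all but boundedly many coordinates tiny, as in the differencing method of Karmarkar--Karp \cite{KK}. Section \ref{sec:conc} does this coherently over a whole chain. Section \ref{sec:reduce} then inserts many nearly independent vectors $w$. The volume lost along the way is a factor that depends only on $d$, while the gain is as large as we like. This proves Theorem \ref{thm:volume}.

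In Section \ref{sec:tor} we show that a sharbly of bounded volume and large rank has many pairs of vectors along which it can be subdivided into decomposable pieces. This gives Theorem \ref{thm:tor} and Corollary \ref{cor:CB}. Theorem \ref{thm:cong} is proved in Section \ref{sec:cong}.

\section{Volumes of sharblies}

In this section we fix notation and collect two elementary tools.

\subsection{Background}

Let $\KK=\R$ if $\cO=\Z$, and $\KK=\C$ otherwise. For $t\in\KK$ or $t\in\KK/\cO$, let $\|t\|$ be the distance from $t$ to $\cO$. For each of our rings there is a constant $\mu<1$ such that $\|t\|\leq\mu$ for all $t$. All constants below are allowed to depend on $\cO$.

We write $\lin S$ for the $\cO$-span of $S$. A \emph{basis} is a set of vectors of $L$ forming a basis of $L\otimes K$, and a \emph{frame} of a lattice is an $\cO$-basis of it. For a basis $b$, the index of $\lin b$ in $L$ is $|\det b|$ or $|\det b|^2$, according to whether $\KK$ is $\R$ or $\C$.

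Consider the exterior algebra over $\Z$ on the set $L\setminus\{0\}$, with the derivation $\del$ that sends each generator to $1$. A finite ordered family $U$ of nonzero vectors gives a monomial $[U]$. The complex $\Sh(L)$ is the quotient of this algebra by the span of the monomials that do not span $L\otimes K$, graded by $\deg U=|U|-n$. Up to a shift it is the chain complex of a full simplex relative to a subcomplex homotopy equivalent to the Tits building, so it resolves $\St(L)$; see \cite{LS} and \cite[Section 2]{Pal}. Our constructions may list a vector twice. In that case the monomial is zero, and we count both copies in volume estimates.

A \emph{face} of a sharbly is a subfamily that still spans, possibly the whole family. A face of a chain is a face of one of its terms. Passing to a face does not increase volume. We write
\[
z\equiv z'\pmod D
\]
if $z-z'$ is the sum of a boundary and a chain of volume at most $D$.

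\subsection{Gale vectors}

Let $U$ be a sharbly of degree $k$. The linear relations among its vectors form a $k$-dimensional subspace of $\KK^U$. Given a basis $r_1,\dots,r_k$ of this subspace, the \emph{Gale vector} of $u\in U$ is $x_u=(r_1(u),\dots,r_k(u))$. Unless we say otherwise, the basis is orthonormal.

If an independent subset $S\subset U$ is replaced by another frame of $\lin S$, then every linear combination of $U$ can be rewritten in terms of the new family. This applies to relations, and hence to Gale vectors, although orthonormality may be lost. The basic example is the \emph{move} that replaces $u'$ by $u+u'$. It changes the coordinates $(c_u,c_{u'})$ to $(c_u-c_{u'},c_{u'})$.

\begin{lemma}\label{lem:gale}
For any basis $r_1,\dots,r_k$ of the relations there is a number $v>0$ such that, for all $Y\subset U$,
\begin{equation}\label{eq:gale}
\vol(U\setminus Y)=v^2\sum_{Y\subset Z\subset U,\ |Z|=k}\bigl|\det(x_u)_{u\in Z}\bigr|^2 .
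\end{equation}
Moreover:
\begin{enumerate}
\item The number $v$ is unchanged by a change of frame as above. It is also unchanged if we adjoin a vector $w=\sum c_uu$ to $U$ and the relation $(c,-1)$ to the basis.
\item If the basis is orthonormal, then $v^2=\vol(U)$, $\sum_u|x_u|^2=k$ and $\vol(U\setminus u)=|x_u|^2\vol(U)$.
\item We have $\vol(U\cup w)=(1+|c|^2)\vol(U)$, where $c\in\KK^U$ is the shortest solution of $w=\sum c_uu$.
\item For any basis, $\vol(U\setminus u)\leq v^2|x_u|^2\bigl(\sum_{u'}|x_{u'}|^2\bigr)^{k-1}$ and $\vol(U)\leq v^2\bigl(\sum_{u'}|x_{u'}|^2\bigr)^{k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maximal minors of $\KK^U\to L\otimes\KK$ are proportional, up to sign, to the complementary minors of its kernel. The factor is determined by the induced isomorphism of top exterior powers. This gives \eqref{eq:gale} and (1). Part (2) follows from the Cauchy--Binet formula. So does (3), since the shortest $c$ is orthogonal to the relations. Part (4) is Hadamard's inequality.
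\end{proof}

\subsection{Augmented frames}

The following is a variant of a notion of Church--Putman \cite{CP}.

\begin{definition}
An \emph{augmented frame} of a lattice $M$ is a frame $b$ together with vectors $\pm u_i\pm u_i'$ for some disjoint pairs $\{u_i,u_i'\}\subset b$. The triples $\{u_i,u_i',\pm u_i\pm u_i'\}$ are its \emph{triangles}.
\end{definition}

An augmented frame with $t$ triangles contains exactly $3^t$ bases of $M$, obtained by omitting one vector from each triangle. All of them are frames, and any of them can play the role of $b$. Augmented frames span a subcomplex of $\Sh(M)$.

\begin{lemma}\label{lem:cone}
Let $\Sigma$ be a simplicial complex whose vertices are labelled by two-element subsets of some set. Suppose that $\Delta$ is a set of $2d+1$ vertices with disjoint labels, and that each simplex $W$, including the empty one, remains a simplex when we add the set $\Delta_W$ of all vertices of $\Delta$ whose labels are disjoint from those of $W$. Then the augmented chain complex of $\Sigma$, graded by the number of vertices, is acyclic in degrees $\leq d$.
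\end{lemma}

\begin{proof}
If $|W|\leq d$, then $\Delta_W$ is nonempty. The union of the simplices $W'\cup\Delta_{W'}$ over all $W'\subset W$ is a cone with apex any vertex of $\Delta_W$. These cones form an acyclic carrier, which gives a contraction in degrees $\leq d$.
\end{proof}

\section{Concentrating the coordinates of a chain}\label{sec:conc}

Fix $d\geq0$ and put $C_0=(3d+3)^{d+1}$. In this section we replace a chain by one whose relevant coordinates are concentrated on boundedly many vectors, while losing only a factor $C_0^2$ in volume.

\begin{definition}
A sharbly is \emph{$B$-concentrated} if its Gale vectors satisfy $\sum_u|x_u|^{3/2}\leq B$. A basis $b$ is \emph{$B$-tame} if the finite group $L/\lin b$ has an enumeration $g_1,g_2,\dots$ such that the coordinates $c_{i,u}\in\KK/\cO$ of $g_i$ satisfy
\[
\sum_{u\in b}\|c_{i,u}\|^{3/2}\leq 4^{2^i}B\qquad\text{for all }i .
\]
\end{definition}

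These conditions are used through the following observation. If $a_u\geq0$ and $\sum a_u^{3/2}\leq B$, then for every $\delta>0$,
\begin{equation}\label{eq:tail}
\#\{u: a_u>\delta\}\leq B\delta^{-3/2}\qquad\text{and}\qquad\sum_{a_u\leq\delta}a_u^2\leq B\delta^{1/2}.
\end{equation}

\begin{prop}\label{prop:conc}
For every $A\geq1$ there is $B$, depending only on $d$ and $A$, with the following property. Let $E>0$, and let $z\in\Sh_d(L)$ have volume at most $AE$, with $\del z$ of volume at most $E$. Then $z\equiv z'\pmod{C_0E}$ for a chain $z'$ of volume at most $C_0AE$, such that every face of $z'$ of volume greater than $C_0E$
\begin{enumerate}
\item is $B$-concentrated, and
\item contains a $B$-tame basis $b$, for which $|\det b|$ is the largest absolute value of a determinant in some face of $z$ of volume greater than $E$.
\end{enumerate}
\end{prop}

\begin{proof}
Call a face of $z$ \emph{large} if its volume exceeds $E$. In a sharbly of degree $k$, each basis lies in $2^k$ faces. So a large face has at most $F=2^dA$ large faces of its own. Implied constants in this proof depend only on $d$ and $A$.

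\paragraph{Step 1: Admissible frames.}
For each large $\tau$, choose a basis $b(\tau)\subset\tau$ with $|\det b(\tau)|$ maximal, and enumerate $L/\lin{b(\tau)}$. Let $c^{\tau,i}_u\in\KK/\cO$ be the coordinates of the $i$-th element. We set $c^{\tau,i}_u=0$ if $u\notin b(\tau)$ or if $i$ exceeds the order of the group.

Fix a large $\sigma$. To each $u\in\sigma$ attach the datum $\zeta_u=(x_u,y_u)$. Here $x_u$ is the Gale vector of $u$ in $\sigma$, and $y_u=(c_u^{\tau,i})_{\tau,i}$, with $\tau$ ranging over the large faces of $\sigma$. We use the norms
\[
\|y\|=\max_{\tau,i}\,2^{-2^i}\|c^{\tau,i}\|,\qquad|\zeta|=\max(|x|,\|y\|).
\]
Let $M(\sigma)$ be the set of $u\in\sigma$ that lie in $b(\tau)$ for every large $\tau\subset\sigma$ and satisfy $|x_u|^2\leq1/A$. It is independent, and contains all but at most $dF+dA$ vectors of $\sigma$.

For a frame $b$ of $\lin{M(\sigma)}$, let $\sigma_b=(\sigma\setminus M(\sigma))\cup b$. Rewriting coordinates gives data $\zeta_u$ for all $u\in\sigma_b$. Put
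\[
N(b)=\sum_{u\in\sigma_b}|\zeta_u|^{3/2}.
\]
Call $b$ \emph{admissible} if
\begin{equation}\label{eq:adm}
|x_u|^2\leq\frac1A\ \text{ for all }u\in b,\qquad\text{and}\qquad\sum_{u\in\sigma_b}|x_u|^2+\frac{N(b)}{1+N(b)}\leq d+1 .
\end{equation}
The frame $M(\sigma)$ itself is admissible. Let $X(\sigma)\subset\Sh(\lin{M(\sigma)})$ be spanned by the augmented frames all of whose frames are admissible. For a constant $B_0$ chosen below, let $X'(\sigma)\subset X(\sigma)$ be spanned by those whose frames also satisfy $N(b)\leq B_0$.

\paragraph{Step 2: The quotient $X(\sigma)/X'(\sigma)$ is acyclic in degrees $\leq d$.}
Let $b$ be admissible, and put $N=N(b)$ and $\lambda=(1+N)^{-2}$. We sort the vectors $u\in b$ with $\zeta_u\neq0$ into classes. First sort them into the shells $\rho<|\zeta_u|\leq2\rho$, for $\rho=\frac12,\frac14,\dots$. Then subdivide each shell according to $y_u$ and $x_u$, as follows.

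\begin{itemize}
\item Subdivide so that the $y_u$ in one class differ by at most $\rho/2$. Only the indices $i$ with $2^{-2^i}>\rho/2$ matter, and each such coordinate needs a bounded number of pieces. This multiplies the number of classes by $O(1)^{F\log_2\log_2(2/\rho)}=O(\rho^{-1})$.
\item Put $\xi=\lambda\rho/(4\sqrt A)$. The ball $|x|\leq\xi$ is one piece. Cover the rest of the ball $|x|\leq2\rho$ by the annuli $2^a\xi<|x|\leq2^{a+1}\xi$, and cut each annulus into $O(1)$ pieces of diameter at most $\min(2^a\xi,\rho/2)$. This multiplies the number of classes by $O(\log(2+N))$.
\end{itemize}

Call $\{u,u'\}$ a \emph{good pair} if $u$ and $u'$ lie in the same class. Replacing either of them by $u+u'$ replaces one of $\zeta_u,\zeta_{u'}$ by $\pm(\zeta_u-\zeta_{u'})$, which has norm at most $\rho/2$. This lowers $N$ by at least $\rho^{3/2}/2$. The new Gale vector is either no longer than the one it replaces, or has squared length at most $4\xi^2\leq\min(1/A,\lambda\rho^{3/2}/2)$.

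The function $t/(1+t)$ has derivative at least $\lambda$ on $[0,N]$. We therefore obtain the following statement.
\begin{itemize}
\item[$(*)$] Let $b'$ be an admissible frame with $N(b')\leq N$, and suppose that it contains some disjoint good pairs of $b$ with unchanged data. Making a move at one or more of these pairs gives an admissible frame $b''$ with $N(b'')<N(b')$.
\end{itemize}

Suppose that $b$ does not have $2d+1$ disjoint good pairs. After removing at most $4d$ vectors, every class then has at most one element. Hence
\[
N\leq O(1)+\sum_\rho O\bigl(\rho^{-1}\log(2+N)\bigr)(2\rho)^{3/2}=O(\log(2+N)),
\]
and so $N=O(1)$. Choose $B_0$ to be this bound. Every admissible $b$ with $N(b)>B_0$ then has $2d+1$ disjoint good pairs.

The function $N$ takes finitely many values on admissible frames. Indeed, the $y_u$ lie in a finite group, and the $x_u$ lie in a bounded part of a discrete group because the space of relations is defined over $K$. So we can well-order the admissible frames in a way that refines $N$. Filter $X(\sigma)/X'(\sigma)$ by the last frame contained in an augmented frame.

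The graded piece at a frame $b$ with $N(b)>B_0$ is the augmented chain complex of a simplicial complex. Its simplices are the sets $W$ such that $b\cup W$ is an augmented frame whose other frames are admissible and precede $b$. Label the vertex $\pm u\pm u'$ by $\{u,u'\}$, and let $\Delta$ consist of the sums $u+u'$ for $2d+1$ disjoint good pairs. By $(*)$, Lemma \ref{lem:cone} applies. So all graded pieces are acyclic in degrees $\leq d$.

\paragraph{Step 3: Assembling the complexes $X(\sigma)$.}
Let $\tau\subset\sigma$ be large. The relations of $\tau$ form a subspace of those of $\sigma$. So the Gale vectors for $\tau$ are orthogonal projections of those for $\sigma$, both before and after a change of frame. The data $y_u$ for $\tau$ are part of those for $\sigma$. It follows that $M(\sigma)\subset M(\tau)$, and that adjoining the vectors of $M(\tau)\setminus M(\sigma)$ maps $X(\sigma)$ to $X(\tau)$ and $X'(\sigma)$ to $X'(\tau)$.

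Form the complex
\[
\mathbb X=\bigoplus_{\sigma\text{ large}}[\sigma\setminus M(\sigma)]\otimes X(\sigma).
\]
Its differential is the sum of the differential of $X(\sigma)$ and the signed omissions of those $u\in\sigma$ for which $\sigma\setminus u$ is large. Such vectors $u$ lie outside $M(\sigma)$. Define $\mathbb X'\subset\mathbb X$ in the same way using $X'(\sigma)$. By Step 2, $\mathbb X/\mathbb X'$ is acyclic in degrees $\leq d$.

We claim that the exterior product defines a chain map, in degrees $\leq d+1$, from $\mathbb X$ to the quotient of $\Sh(L)$ by the chains of volume at most $C_0E$. Let $U=(\sigma\setminus M(\sigma))\cup V$, where $V$ is an augmented frame in $X(\sigma)$ with at most $d+1$ triangles. Every basis in $U$ lies in $\sigma_b$ for one of the frames $b\subset V$. By Lemma \ref{lem:gale} and \eqref{eq:adm}, any $u\in U$ outside the triangles therefore satisfies
\begin{equation}\label{eq:facet}
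\vol(U\setminus u)\leq(d+1)^d\,\vol(\sigma)\sum_{b\subset V}|x^b_u|^2,
\end{equation}
where $x_u^b$ is the Gale vector of $u$ in $\sigma_b$. The terms of $\del[U]$ that are missing from the differential of $\mathbb X$ are of two kinds.
\begin{itemize}
\item The omitted vector $u$ is in $\sigma\setminus M(\sigma)$ and $\sigma\setminus u$ is not large. Then $\vol(\sigma)|x^b_u|^2=\vol(\sigma\setminus u)\leq E$.
\item The omitted vector $u$ is in $V$, outside the triangles. Then $\vol(\sigma)|x_u^b|^2\leq AE/A=E$.
\end{itemize}
In both cases \eqref{eq:facet} gives $\vol(U\setminus u)\leq C_0E$. This proves the claim. In the same way, $\vol(U)\leq C_0AE$.

The chain $z$ lifts to a cycle of $\mathbb X$, by using the frames $M(\sigma)$. This cycle is homologous to a cycle of $\mathbb X'$, whose image we take as $z'$.

\paragraph{Step 4: The properties of $z'$.}
By Step 3, every face of $z'$ of volume greater than $C_0E$ has the form $U=(\sigma\setminus M(\sigma))\cup V$ with $V$ in $X'(\sigma)$. The squared length of the Gale vector of $u$ in $U$ is $\vol(U\setminus u)/\vol(U)$. For $u$ outside the triangles this is $O(\sum_b|x^b_u|^2)$ by \eqref{eq:facet}, and for the at most $3d$ other vectors it is at most $1$. Since $N(b)\leq B_0$ for all $b\subset V$, property (1) follows.

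For any frame $b\subset V$, the set $(b(\sigma)\setminus M(\sigma))\cup b$ is a frame of $\lin{b(\sigma)}$. It is $B_0$-tame because $N(b)\leq B_0$. This proves (2).
\end{proof}

\begin{corollary}\label{cor:conc}
For every $A\geq1$ there is $B$ with the following property. For $z$ as in Proposition \ref{prop:conc}, put $E'=C_0^2E$. Then $z\equiv z'\pmod{E'}$ for a chain $z'$ of volume at most $AE'$, such that every face of $z'$ of volume greater than $E'$ is $B$-concentrated and contains a $B$-tame basis $b$ with $|\det b|^2\geq E'/B$.
\end{corollary}

\begin{proof}
Let $U$ be a $B$-concentrated sharbly of degree at most $d$. By \eqref{eq:tail} there is a subset $T\subset U$, of size bounded in terms of $B$, with $\sum_{u\notin T}|x_u|^2\leq1/2$. By Lemma \ref{lem:gale}(2), the bases that omit only vectors of $T$ account for at least half of $\vol(U)$. So $U$ contains a basis with $|\det|^2\geq\vol(U)/(2(1+|T|)^d)$.

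Now apply Proposition \ref{prop:conc} twice, first with $E$ and then with $C_0E$. The large faces in the second application are concentrated by the first. Property (2) then gives the bound on $|\det b|$, after enlarging $B$.
\end{proof}

\section{Reducing the volume}\label{sec:reduce}

In this section we prove Theorem \ref{thm:volume}. This is where we use the inequality $\mu<1$.

\subsection{Shortening a vector}

\begin{lemma}\label{lem:short}
There is a constant $C_1\geq3$ with the following property. Let $S$ be a finite independent set of vectors. To each $u\in S$ attach a number $c_u\in\KK$ and a vector $x_u$ of some inner product space over $\KK$, and rewrite both as coordinates under changes of frame. Then $[S]=\del\gamma+p$ in $\Sh(\lin S)$, where $p$ is a combination of frames, $\gamma$ is a combination of augmented frames with one triangle, and:
\begin{enumerate}
\item every frame $b$ that occurs in $p$, or inside a term of $\gamma$, is obtained from $S$ by at most $2|S|$ moves and satisfies $\sum_{u\in b}|x_u|^2\leq C_1\sum_{u\in S}|x_u|^2$;
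\item every frame $b$ that occurs in $p$ satisfies $1+\sum_{u\in b}\|c_u\|^2\leq C_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo the boundary of $b\cup\{u+u'\}$, a frame $b$ is a signed sum of the two frames obtained by a move at $\{u,u'\}$. In each of them one of the two coordinates keeps its value, and the other becomes a difference. We describe one \emph{pass} of such steps, following both branches at every step.

At first all coordinates are active. When $m\geq2$ are active, set aside the $\lfloor m/4\rfloor$ with largest $|x_u|$ and the $\lfloor m/4\rfloor$ with largest $\|c_u\|$. At least $\max(2,m/2)$ remain. Among these, use the pair with $\|c_u-c_{u'}\|$ smallest. The coordinate that becomes a difference is no longer active. Active coordinates always keep their initial values.

Let $x^{(j)}$ and $c^{(j)}$ be the $j$-th largest initial values of $|x_u|$ and $\|c_u\|$, and put $j=\lfloor m/4\rfloor+1$. The difference formed at stage $m$ has $|x|\leq2x^{(j)}$. Summing over $m$ shows that $\sum|x_u|^2$ grows by a factor of at most $17$ during the pass. By the pigeonhole principle in a disc of radius $c^{(j)}$, the same difference has $\|c\|=O(c^{(j)}m^{-1/2})$. So a bound $c^{(j)}=O(j^{-\alpha})$ before the pass becomes $c^{(j)}=O(j^{-\alpha-1/2})$ after it. We start with $\alpha=0$. After two passes we have $c^{(j)}=O(1/j)$, which proves the lemma.
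\end{proof}

\subsection{Blocks}

A \emph{block} consists of an independent set $S\subset L$, a vector $w\in L\setminus\lin S$, a vector $w^\circ=\sum_{u\in S}c_uu$ with $c_u\in\KK$, and a choice of $\gamma$ and $p=\sum n_b[b]$ as in Lemma \ref{lem:short}. Its \emph{error} is $e=w-w^\circ$.

For each frame $b$ in $p$, subtract an element of $\lin S$ from both $w$ and $w^\circ$ to get vectors $w_b$ and $w_b^\circ$, in such a way that the coordinates of $w_b^\circ$ in $b$ satisfy $|c_u|=\|c_u\|$. Note that $w_b\neq0$. In the exterior algebra, put
\[
h=\gamma+\sum n_b[w_b]\wedge[b],\qquad q=[S]-\del h .
\]
Each term of $h$ or $q$ is a subset of a frame of $\lin S$ with one extra vector. Define the \emph{model volume} of such a subset to be its volume relative to the lattice $\lin S$, after $w_b$ is replaced by $w_b^\circ$. It is zero if the subset does not span. The terms of $h$ have model volume at most $C_1$. The terms of $q$ either have model volume zero, or arise by exchanging a vector of $b$ for $w_b$. So they have model volume at most $\mu^2$.

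Given $\kappa$ blocks with disjoint sets $S_1,\dots,S_\kappa$, let $\mathbf S$ be the union of these sets and put
\[
\mathbf h=\sum_{j=1}^\kappa\pm\,q_1\wedge\dots\wedge q_{j-1}\wedge h_j\wedge[S_{j+1}]\wedge\dots\wedge[S_\kappa],
\]
with signs chosen so that the boundary telescopes. Define the model volume of a product to be the product of the model volumes. Then
\begin{equation}\label{eq:macro}
\text{the terms of }\mathbf h\text{ have model volume}\leq C_1,\quad\text{and those of }\del\mathbf h-[\mathbf S]\text{ have model volume}\leq\mu^{2\kappa}.
\end{equation}

\subsection{The reduction step}

\begin{prop}\label{prop:reduce}
Put $C_2=4C_1^{d+1}$. For all $A,B\geq1$ there is $E_0$ with the following property. Let $E\geq E_0$, and let $z\in\Sh_d(L)$ have volume at most $AE$, with $\del z$ of volume at most $E$. Suppose that every face of $z$ of volume greater than $E$ is $B$-concentrated and contains a $B$-tame basis $b$ with $|\det b|^2\geq E/B$. Then $z\equiv0\pmod{C_2E}$.
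\end{prop}

It is essential that $C_2$ does not depend on $A$.

\begin{proof}
As before, call a face of $z$ \emph{large} if its volume exceeds $E$. Each large face has at most $2^dA$ large faces. Choose $\kappa$ with $\mu^{2\kappa}\leq1/A$. Let $\delta>0$ be a small number, to be fixed in Step 2 in terms of $d$ and $A$. Implied constants depend only on $d$ and $A$. We call a quantity \emph{bounded} if it has a bound in terms of $d$, $A$ and $B$.

\paragraph{Step 1: Choosing blocks.}
To each large $U$ we assign $\kappa$ blocks in turn, by induction on $\deg U$. The blocks \emph{preceding} a given block of $U$ are the earlier blocks of $U$ and the blocks of the proper large faces of $U$. There are $O(1)$ of them. We require the following for every block $(S,w,w^\circ)$ of $U$ and every large face $\sigma\subset U$.
\begin{enumerate}
\item[(a)] The set $S$ has bounded size, is contained in $\sigma$, and is disjoint from the sets of all preceding blocks.
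\item[(b)] The Gale vectors of $\sigma$ satisfy $\sum_{u\in S}|x_u^\sigma|^2\leq\delta^2$.
\item[(c)] The error is written as $e=\sum_{u\in\sigma}e^\sigma_uu$ with $|e^\sigma|\leq\delta$. This bound persists when the sets of any disjoint preceding blocks contained in $\sigma$ are replaced by frames occurring in those blocks.
\end{enumerate}

Let $b\subset U$ be the given tame basis. Let $T\subset U$ be the union of the sets of the preceding blocks, the set $U\setminus b$, the sets $U\setminus\sigma$ for large $\sigma$, and the sets $\{u\in\sigma:|x_u^\sigma|>\delta^4/B^2\}$ for large $\sigma$. By \eqref{eq:tail} and induction, $T$ has bounded size. Any $S\subset U\setminus T$ of bounded size satisfies (a) and (b).

Let $\eta>0$ be small, with $1/\eta$ bounded. By the pigeonhole principle there is a bounded number $i_0$ such that, among any $i_0$ elements of $L/\lin b$, two have coordinates on $T\cap b$ that differ by at most $\eta$ in the $\ell^2$ norm modulo $\cO$. The group has at least $(E/B)^{1/2}$ elements, so if $E_0$ is large we can apply this to $g_1,\dots,g_{i_0}$. The difference of the two elements is represented by a vector
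\[
w=\sum_{u\in b}c_uu\in L\setminus\lin b,\qquad|c_u|=\|c_u\| .
\]
By tameness, $\sum|c_u|^{3/2}$ is bounded. By \eqref{eq:tail} there is a set $S\subset b\setminus T$ of bounded size with $\sum_{u\notin S}|c_u|^2\leq2\eta^2$. Put $w^\circ=\sum_{u\in S}c_uu$.

By Lemma \ref{lem:gale}(3), each of the at most $d$ vectors of $U\setminus\sigma$ is a combination of $\sigma$ whose coefficient vector has squared length at most $A$. So we can choose $e^\sigma$ with $|e^\sigma|=O(\eta)$. The frames of preceding blocks arise from a bounded number of moves, so they change lengths by a bounded factor. Hence (c) holds for a suitable $\eta$. Chains of preceding blocks have length at most $(d+1)\kappa$, so all bounds in this induction, including $E_0$, are independent of $L$ and $z$.

To complete the block we apply Lemma \ref{lem:short}. For $x_u$ we take the list of the Gale vectors $x_u^\sigma$ for all large $\sigma\subset U$, together with all the coefficients $e_u^\sigma$ chosen for this block and for the preceding ones, extended by zero where they are not defined. By (b) and (c), $\sum_{u\in S}|x_u|^2=O(\delta^2)$. The same bound then holds for every frame occurring in the block.

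Write $\mathbf S(U)$ and $\mathbf h(U)$ for the set and the chain associated to the $\kappa$ blocks of $U$.

\paragraph{Step 2: A volume estimate.}
Let $\sigma\subset\tau_1\subsetneq\dots\subsetneq\tau_t$ be large, with $t\leq d+1$. By (a), the sets $S_j$ of all the blocks of $\tau_1,\dots,\tau_t$ are disjoint and lie in $\sigma$. Let $\sigma_0$ be the complement of their union in $\sigma$. In each block choose a set $V_j$ that is either an occurring frame $b_j$, or a term of $h_j$, consisting of such a frame $b_j$ and one extra vector. We claim that if $\delta$ is small, then for all $Y\subset\sigma_0$ and $V_j'\subset V_j$,
\begin{equation}\label{eq:model}
\vol\Bigl((\sigma_0\setminus Y)\cup\bigcup_jV_j'\Bigr)^{1/2}\leq\Bigl(\vol(\sigma\setminus Y)\prod_j(\text{model volume of }V_j')\Bigr)^{1/2}+E^{1/2}.
\end{equation}

Let $R$ be the matrix of the following basis of relations for $\sigma_0\cup\bigcup V_j$. Its first rows are an orthonormal basis of relations of $\sigma$, rewritten in the frames $b_j$. There is one further row for each extra vector. For an extra vector $u+u'$ it is the obvious relation. For $w_{b_j}$ it is the expression of $w_{b_j}^\circ$ in $b_j$, plus the rewritten vector $e^\sigma$, with coefficient $-1$ on $w_{b_j}$. By Lemma \ref{lem:gale}, formula \eqref{eq:gale} holds for $R$ with $v^2=\vol(\sigma)$.

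Let $R_0$ be obtained from $R$ by dropping the summands $e^\sigma$, and by replacing with zero the entries of the first rows in the columns $b_j$. Then each row of $R-R_0$ has length $O(\delta)$. For the first rows this follows from the choice of $x_u$ in Step 1. For the error of a block, condition (c) controls the coordinates in $\sigma_0$ and in the preceding blocks. The choice of $x_u$ controls the coordinates in the block itself and in the blocks that it precedes.

Both matrices have $O(1)$ rows, each of length $O(1)$. So their vectors of maximal minors differ by $O(\delta)$ in the $\ell^2$ norm. The matrix $R_0$ is block diagonal, so the right side of \eqref{eq:gale} for $R_0$ is a product. The factor for $\sigma_0$, including $v^2$, is at most $\vol(\sigma\setminus Y)$, and the other factors are the model volumes. This proves \eqref{eq:model} with error term $O(\delta)(AE)^{1/2}$. We now fix $\delta$ so that this is at most $E^{1/2}$.

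\paragraph{Step 3: The null-homotopy.}
Let $\mathbb Y$ be the complex with generators $[\sigma]\otimes(\tau_1,\dots,\tau_t)$ in degree $\deg\sigma+t$, for large $\sigma\subset\tau_1\subsetneq\dots\subsetneq\tau_t$ and $t\geq0$. The differential omits one $\tau_i$, or passes to a large face of $\sigma$ with one vector fewer. For fixed $\sigma$ we get the augmented chain complex of a poset with least element $\sigma$. Hence $\mathbb Y$ is acyclic. The large terms of $z$ form a cycle of $\mathbb Y$ with $t=0$.

Send $[\sigma]\otimes(\tau_1,\dots,\tau_t)$ to the chain obtained from $[\sigma]$ by replacing each factor $[\mathbf S(\tau_i)]$ by $\mathbf h(\tau_i)$, with the usual Koszul signs. By (a), a vector whose omission leaves $\sigma$ large lies outside these factors. So in degrees $\leq d+1$ this map commutes with the differentials except for two kinds of terms.
\begin{itemize}
\item Terms that omit a vector $u\in\sigma_0$ with $\vol(\sigma\setminus u)\leq E$.
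\item Terms in which one $\mathbf h(\tau_i)$ is replaced by a term of $\del\mathbf h(\tau_i)-[\mathbf S(\tau_i)]$.
\end{itemize}
By \eqref{eq:macro}, the product inside the parentheses in \eqref{eq:model} is at most $C_1^{d+1}E$ for the first kind. For the second kind it is at most $AE\cdot\mu^{2\kappa}C_1^d\leq C_1^dE$. So all these terms have volume at most $C_2E$. Since $z$ bounds in $\mathbb Y$, we conclude that $z\equiv0\pmod{C_2E}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Put $A=2C_0^2C_2$. Let $B$ be given by Corollary \ref{cor:conc} and $E_0$ by Proposition \ref{prop:reduce}. Suppose that $z$ has volume at most $AE$, where $E\geq\max(D,E_0)$. Apply the corollary, and then the proposition with $C_0^2E$ in place of $E$. We get $z\equiv0\pmod{AE/2}$. That is, $z$ differs by a boundary from a chain of volume at most $AE/2$. This chain has the same boundary as $z$, so we can repeat the argument until the volume is at most $D'=A\max(D,E_0)$.
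\end{proof}

\section{Syzygies of the Steinberg monoid}\label{sec:tor}

In this section we prove Theorem \ref{thm:tor} and Corollary \ref{cor:CB}. We first restate Theorem \ref{thm:volume} in a form that is compatible with tensor products.

\begin{lemma}\label{lem:retract}
For each lattice $L$ there are a chain map $f:\Sh(L)\to\Sh(L)$ and a homotopy $H$ with $1-f=\del H+H\del$, such that the volume of $f[U]$ is bounded in terms of $\deg U$, and the volume of $H[U]$ is bounded in terms of $\deg U$ and $\vol(U)$. The bounds do not depend on $L$.
\end{lemma}

\begin{proof}
We induct on the degree. The chain $z=[U]-H\del[U]$ has boundary $f\del[U]$. By Theorem \ref{thm:volume} we can write $z=f[U]+\del H[U]$, with $f[U]$ as required. The volume of $\del H[U]=z-f[U]$ is bounded in terms of $\deg U$ and $\vol(U)$. Applying the theorem in the next degree, we can change $H[U]$ by a boundary so that its volume is bounded in the same way.
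\end{proof}

\subsection{Sharblies of bounded volume and large rank}

A decomposition $L=L_1\oplus\dots\oplus L_m$ into nonzero summands is \emph{adapted} to a sharbly $U$ if each vector of $U$ lies in some $L_i$. The projections of any two adapted decompositions commute, since they are diagonal in a basis taken from $U$. So there is a unique finest adapted decomposition. We call its summands the \emph{factors} of $U$. Passing to a face can only refine it. Let $Q_m(L)$ be the subquotient complex of $\Sh(L)$ spanned by the sharblies with exactly $m$ factors.

\begin{lemma}\label{lem:series}
Given $d$, $m$ and $D$, the following holds for all lattices $L$ of large enough rank. Every cycle of $Q_m(L)$ of degree $d$ and volume at most $D$ is the boundary of a chain of volume at most $3^{d+1}D$.
\end{lemma}

\begin{proof}
Let $U$ have $m$ factors, degree at most $d$ and volume at most $D$. Call $\{u,u'\}\subset U$ a \emph{series pair} if both vectors lie in factors of rank at least $3$, and some $\chi\in\Hom(L,\cO)$ has $\chi(u)=1$ and $\chi(u')=-1$ and vanishes on the rest of $U$. The two vectors then lie in the same factor, since otherwise the restriction of $\chi$ to the factor of $u$ would split off $\cO u$. Also $u+u'\neq0$, since otherwise $\chi$ would split off $\cO u$.

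We first show that $U$ has $2d+1$ disjoint series pairs if the rank is large. Choose a basis $b\subset U$ with $|\det b|$ maximal, and let $\chi_u$ for $u\in b$ be its coordinate functionals. The class of $\chi_u$ modulo $\Hom(L,\cO)$ lies in a group of order at most $D$. Its values on the vectors of $U\setminus b$ lie in $(\det b)^{-1}\cO$ and have absolute value at most $1$, by Cramer's rule. So the number of possibilities for the class and these values is bounded in terms of $d$ and $D$. At most $2m$ vectors of $b$ lie in factors of rank $\leq2$. If two of the others give the same class and values, then $\chi_u-\chi_{u'}$ shows that they form a series pair. The claim follows from the pigeonhole principle.

Let $\mathbb D$ be the complex generated by the symbols $[U]\otimes\pi$, where $U$ is as above and $\pi$ is an oriented set of disjoint series pairs of $U$. The differential omits a pair from $\pi$, or omits a vector $v$ outside the pairs such that $U\setminus v$ is a sharbly with $m$ factors. Omitting a member $u$ of a series pair splits off $\cO u'$ and so increases the number of factors. This shows that $\mathbb D$ is a complex. By Lemma \ref{lem:cone}, applied for each $U$, it is acyclic in degrees $\leq d$.

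Send $[U]\otimes\pi$ to the sharbly $U_\pi$ obtained by adjoining $u+u'$ for each pair in $\pi$. It has the same factors as $U$, and volume at most $3^{|\pi|}D$ by Lemma \ref{lem:gale}(3). To see that this is a chain map $\mathbb D\to Q_m(L)$, we check that the unwanted faces of $U_\pi$ have more than $m$ factors.

Omitting a member $u$ of a pair again splits off $\cO u'$, since $\chi$ vanishes on all the adjoined sums. Suppose next that $v$ is outside the pairs and that $U\setminus v$ has more than $m$ factors. Each pair of $\pi$ either lies in one factor of $U\setminus v$, or its members span two factors of rank $1$. Merging the pairs of factors of the second kind gives a decomposition adapted to $U_\pi\setminus v$. It is still strictly finer than that of $U$, because series pairs lie in factors of $U$ of rank at least $3$.

The given cycle lifts to $\mathbb D$, with $\pi$ empty. It bounds there, and the lemma follows.
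\end{proof}

\subsection{The bar complex}

\begin{proof}[Proof of Theorem \ref{thm:tor}]
Let $\BB(L)$ be the bar complex formed from $\Sh$ in place of $\St$, with the exterior product as multiplication. Since $\Sh(L_i)$ is a free resolution of the free abelian group $\St(L_i)$, the homology of $\BB(L)$ is $\Tor_*(L)$. A generator $[U_1]\otimes\dots\otimes[U_p]$ amounts to a sharbly $U$ of $L$ together with an ordered partition of its factors into $p$ parts. It has degree $p+\deg U$, and we give it the volume $\vol(U)=\prod\vol(U_i)$.

Suppose that $\Tor_j(L_i)\neq0$ for a fixed $j$ and a sequence of lattices $L_i$ whose ranks tend to infinity. For a sequence of complexes $C(L_i)$ whose generators have volumes, let $C^\sharp$ be the complex of all sequences of chains, modulo those that are eventually zero. Let $C^\flat\subset C^\sharp$ consist of the sequences of bounded volume. Our assumption gives $\tH_j(\BB^\sharp)\neq0$. We show that $\BB^\sharp/\BB^\flat$ and $\BB^\flat$ are both acyclic, which is a contradiction.

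Filter the first complex by $p$. This filtration is finite in each degree, and the graded pieces carry only the differential of $\Sh$. On them, Lemma \ref{lem:retract} gives a chain map $f^{\otimes p}$, with image in the sequences of bounded volume. It also gives a homotopy $\sum\pm f\otimes\dots\otimes f\otimes H\otimes1\otimes\dots\otimes1$ from $f^{\otimes p}$ to the identity, which preserves such sequences. So $\BB^\sharp/\BB^\flat$ is acyclic.

For $\BB^\flat$, fix a sharbly $U$ with $m$ factors and consider only the part of the differential that multiplies. This gives the complex of ordered partitions of an $m$-element set, which is the shifted augmented chain complex of a Coxeter complex of type $A$. Its homology is $\Z$, concentrated in $p=m$, and all its generators have the same volume.

Filtering by $\deg U$, we draw two conclusions. First, the subcomplex of $\BB^\flat$ on sharblies with more than $k$ factors is acyclic in degrees $\leq k$. Second, the subquotient on sharblies with exactly $m$ factors is quasi-isomorphic to $Q_m^\flat$ shifted by $m$. Each $Q_m^\flat$ is acyclic by Lemma \ref{lem:series}. Hence $\BB^\flat$ is acyclic in degrees $\leq k$, for every $k$.
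\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CB}]
Miller--Patzt--Wilson \cite[Theorem 6.3 and Corollary 4.23]{MPW} construct a simplicial complex $\mathcal T^{1,1}(\cO^n)$ with
\[
\widetilde\tH_j(\mathcal T^{1,1}(\cO^n))\cong\Tor_{j-n+3}(\cO^n);
\]
see also \cite[Proposition 3.2]{BMP}. Up to homotopy, $\CB_n(\cO)$ is a wedge summand of $\mathcal T^{1,1}(\cO^n)$, by \cite[Theorem 2.8 and Propositions 2.9 and 2.10]{BMP}. The corollary now follows from Theorem \ref{thm:tor}.
\end{proof}

\section{The high degree cohomology of some congruence subgroups}\label{sec:cong}

In this section we prove Theorem \ref{thm:cong}. Let $k$ be an algebraically closed field and $\psi:\cO^\times\to k^\times$ a character. Put
\[
V_n=k[\Hom(\cO^n,G)]\otimes(\psi\circ\det),\qquad\mathcal H_{n,q}=\tH_q(\GL_n(\cO);\St_n\otimes V_n).
\]
The restriction of $V_{n+n'}$ to $\GL_n(\cO)\times\GL_{n'}(\cO)$ is $V_n\otimes V_{n'}$. So $\mathcal H=\bigoplus_{n\geq1,\,q\geq0}\mathcal H_{n,q}$ is an associative bigraded algebra.

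\begin{lemma}\label{lem:H0}
We have $\mathcal H_{n,0}=0$ for $n\geq|G|+2$.
\end{lemma}

\begin{proof}
By \cite{AR}, this group is spanned by the classes $[b]\otimes\theta$ with $b$ a frame of $\cO^n$. If fewer than two vectors of $b$ lie in $\ker\theta$, then two other vectors $u,u'$ have $\theta(u)=\theta(u')$. The boundary of $b\cup\{u-u'\}$ expresses $[b]$ through frames with one more vector in $\ker\theta$. So we may assume that $b$ contains two vectors $u,u'\in\ker\theta$.

Consider the relation $[u,u',\dots]=[u,u+u',\dots]+[u+u',u',\dots]$. Its three terms are carried to one another by elements of $\SL_n(\cO)$ that fix $\theta$. So the class of $[b]\otimes\theta$ equals twice itself, and is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cong}]
We show by induction on $d$ that $\mathcal H_{n,d}=0$ for $n$ large, with a bound that does not depend on $k$ or $\psi$. The case $d=0$ is Lemma \ref{lem:H0}. Let $d\geq1$, and assume that $\mathcal H_{n,q}=0$ for all $q<d$ and $n>r$.

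We use the bar spectral sequence, as in \cite{MNP} and \cite[Proposition 3.3]{BMP}. Tensor the bar complex of $\St$ with $V_n$ and take the homology of $\GL_n(\cO)$. By Shapiro's lemma, $E^1_{p,q}$ is the part of $\mathcal H^{\otimes p}$ in bidegree $(n,q)$. By Theorem \ref{thm:tor}, $E^\infty_{1,d}=0$ for $n\geq n_0(d+1)$.

For $s\geq2$, the differential $d^s$ into $E^s_{1,d}$ comes from $E^s_{s+1,d-s+1}$, which vanishes if $n>(d+2)r$. So for $n$ greater than some $r'$, the multiplication map $E^1_{2,d}\to E^1_{1,d}=\mathcal H_{n,d}$ is surjective. For such $n$, a product of two classes of positive degree and total degree $d$ is zero by induction. So every class of degree $d$ and rank greater than $r'$ is a sum of products in which one factor has degree $0$.

Iterating, $\mathcal H_{n,d}$ is spanned by products $axa'$, where $x$ has rank at most $r'$, and each of $a$ and $a'$ has degree $0$ or is absent. If $n>r'+2r$, then $a$ or $a'$ has rank greater than $r$, and the product is zero. This completes the induction.

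The permutation module $k[\GL_n(\cO)/\Gamma_\theta]$ is a direct summand of $k[\Hom(\cO^n,G)]\otimes k[\cO^\times]$, where $\GL_n(\cO)$ acts on the last factor through the determinant. The latter module has a filtration whose quotients are of the form $V_n$. By Shapiro's lemma, $\tH_d(\Gamma_\theta;\St_n\otimes k)=0$ for large $n$ and all $k$. The group $\tH_d(\Gamma_\theta;\St_n)$ is finitely generated, by Borel--Serre duality for a torsion-free normal subgroup of finite index. So it is zero by the universal coefficient theorem. The statement about $\Gamma$ follows from Borel--Serre duality and the transfer.
\end{proof}

\begin{thebibliography}{BMPSW24}

\bibitem[AM26]{AM} T.~Abdelnaim and J.~Miller, \emph{Codimensions one and two cohomology of Hecke congruence subgroups}, arXiv:2606.23519.

\bibitem[AR79]{AR} A.~Ash and L.~Rudolph, \emph{The modular symbol and continued fractions in higher dimensions}, Invent. Math. 55 (1979).

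\bibitem[BS73]{BS} A.~Borel and J.-P.~Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).

\bibitem[BMPSW24]{BMPSW} B.~Br\"uck, J.~Miller, P.~Patzt, R.~J.~Sroka and J.~C.~H.~Wilson, \emph{On the codimension-two cohomology of $\SL_n(\Z)$}, Adv. Math. 454 (2024).

\bibitem[BMP26]{BMP} B.~Br\"uck, J.~Miller and K.~I.~Piterman, \emph{Counterexamples to Rognes' connectivity conjecture}, arXiv:2612.16744.

\bibitem[Byk03]{Byk} V.~A.~Bykovski\u{\i}, \emph{Generating elements of the annihilating ideal for modular symbols}, Funct. Anal. Appl. 37 (2003).

\bibitem[CFP14]{CFP} T.~Church, B.~Farb and A.~Putman, \emph{A stability conjecture for the unstable cohomology of $\SL_n\Z$, mapping class groups, and $\mathrm{Aut}(F_n)$}, Contemp. Math. 620 (2014).

\bibitem[CP17]{CP} T.~Church and A.~Putman, \emph{The codimension-one cohomology of $\SL_n\Z$}, Geom. Topol. 21 (2017).

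\bibitem[Den26]{Deng} T.~Deng, \emph{Vanishing near the virtual cohomological dimension of $\SL_n(\Z)$}, arXiv:2610.39960.

\bibitem[KK82]{KK} N.~Karmarkar and R.~M.~Karp, \emph{The differencing method of set partitioning}, technical report, University of California, Berkeley, 1982.

\bibitem[KMPW22]{KMPW} A.~Kupers, J.~Miller, P.~Patzt and J.~C.~H.~Wilson, \emph{On the generalized Bykovski\u{\i} presentation of Steinberg modules}, Int. Math. Res. Not. (2022).

\bibitem[LS76]{LS} R.~Lee and R.~H.~Szczarba, \emph{On the homology and cohomology of congruence subgroups}, Invent. Math. 33 (1976).

\bibitem[MNP20]{MNP} J.~Miller, R.~Nagpal and P.~Patzt, \emph{Stability in the high-dimensional cohomology of congruence subgroups}, Compos. Math. 156 (2020).

\bibitem[MPW25]{MPW} J.~Miller, P.~Patzt and J.~C.~H.~Wilson, \emph{On rank filtrations of algebraic K-theory and Steinberg modules}, J. Eur. Math. Soc. (2025).

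\bibitem[Pal26]{Pal} U.~Pal, \emph{A projective resolution of the symplectic Steinberg module}, arXiv:2605.06499.

\bibitem[Rog92]{Rog} J.~Rognes, \emph{A spectrum level rank filtration in algebraic K-theory}, Topology 31 (1992).

\end{thebibliography}

\end{document}
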